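\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[total={6.5in,9in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\title{Solvable geometries: quasi-isometric rigidity of thin polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\op}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lie}{\mathfrak}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Gal}{\op{Gal}}
\newcommand{\cU}{\mathcal{U}}
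\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sN}{\mathsf{N}}

\begin{document}
\maketitle

\begin{abstract}
The eigenvalues of a polycyclic group form a group of integer points in an algebraic torus. We determine how much of this arithmetic the geometry of the group retains. Given the algebraic independence of logarithms of algebraic numbers, for which a proof was recently announced, the torus and its subgroup are quasi-isometry invariants modulo their largest arithmetic part. Without that hypothesis we prove a finiteness theorem, and we prove rigidity when the torus is simple and the subgroup has small rank. For example, let $K$ be a number field of degree $n$ with Galois group $S_n$ and unit rank $d$, and let $\Lambda$ be a group of units of rank $r \geq 1$. If $r(r+1) < d$, then every finitely generated group quasi-isometric to $\cO_K \rtimes \Lambda$ is commensurable with it. With the hypothesis this holds for all $r < d$. It fails for $r = d$.
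\end{abstract}

\tableofcontents

\section{Introduction}

A solvable Lie group gives a model geometry in the sense of Thurston when it has a lattice, and lattices are built from units in number fields. Beginning in dimension $4$, the classification of geometries therefore contains infinite families indexed by integer polynomials: the groups $\Sol^4_{m,n}$ of Filipkiewicz \cite{filipk}, and the diagonal groups $\R^4 \rtimes \R$ of Geng \cite[Thm.~1.1(ii)(b)]{geng}. Geng distinguishes all of his solvable geometries from one another except inside this family, where different polynomials may name the same geometry.

The underlying question makes sense in every dimension: does a solvable geometry remember the number field it came from? The geometry $\Sol^3$ does not, since it has lattices coming from every real quadratic field. We show that this is an effect of arithmeticity. The remaining, ``thin'' part of the eigenvalue data can be recovered, and even from the quasi-isometry class alone.

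Let $\Gamma$ be virtually polycyclic. After passing to finite index, the quotient $\Lambda$ of $\Gamma$ by its maximal nilpotent normal subgroup $N$ is free abelian. The eigenvalues of the action on $N$ embed $\Lambda$ as a Zariski dense group of integer points in a $\Q$-torus $T$. We call $(T,\Lambda)$ the \emph{eigenvalue pair} of $\Gamma$, and put
\[ r = \op{rank} \Lambda, \qquad d = \op{rank} T(\Z) . \]
The group is \emph{arithmetic} if $r = d$. In general there is a largest subtorus $T_0$ such that $\Lambda$ contains a finite-index subgroup of $T_0(\Z)$. The \emph{thin part} of $\Gamma$ is $T/T_0$ together with the image of $\Lambda$, and $\Gamma$ is \emph{thin} if $T_0$ is trivial. Two pairs are \emph{isogenous} if a $\Q$-isogeny of the tori matches the subgroups up to finite index. Section~\ref{sec:background} restates all of this as linear algebra.

One part of the result depends on the following statement.
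\begin{quote}
\textbf{(AI)} Logarithms of algebraic numbers that are linearly independent over $\Q$ are algebraically independent.
\end{quote}
This is a special case of Schanuel's conjecture. According to \cite[Remark~1]{lawton}, OpenAI announced a proof of that conjecture, with a formalization in Lean, on December 12, 2026. We have not examined that proof, so we carry (AI) as an explicit hypothesis wherever it is used.

\begin{thm}[\textbf{Rigidity of eigenvalue pairs}] \label{thm:main}
Let $\Gamma$ and $\Gamma'$ be quasi-isometric virtually polycyclic groups.
\begin{enumerate}[(i)]
    \item If (AI) holds, then the thin parts of $\Gamma$ and $\Gamma'$ are isogenous. (Prop.~\ref{prop:general})
    \item The following hold without (AI).
    \begin{enumerate}[(a)]
        \item The groups have the same $r$ and the same $d$. In particular, arithmeticity is a quasi-isometry invariant. (Cor.~\ref{cor:identify})
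        \item If $\Gamma$ has no rational direction (Defn.~\ref{defn:rational}), then its quasi-isometry class contains only finitely many eigenvalue pairs up to isogeny. (Prop.~\ref{prop:finite})
        \item If $T$ is $\Q$-simple and $2r < d$, then the tori of $\Gamma$ and $\Gamma'$ are isogenous. In particular, they have the same splitting field. (Prop.~\ref{prop:half})
        \item If $T$ is $\Q$-simple or $r = 1$, and if $r(r+1) < d$, then the eigenvalue pairs of $\Gamma$ and $\Gamma'$ are isogenous. (Prop.~\ref{prop:small})
    \end{enumerate}
\end{enumerate}
\end{thm}

The eigenvalue pair often determines the group up to (abstract) commensurability. In those cases the quasi-isometry class is a single commensurability class.

\begin{cor}[\textbf{Quasi-isometric implies commensurable}] \label{cor:fields}
Let $K$ be a number field of degree $n$ and unit rank $d$ whose Galois closure has group $S_n$. Let $\Lambda \subseteq \cO_K^\times$ be a subgroup of rank $r \geq 1$. Suppose that $r(r+1) < d$, or that $r < d$ and (AI) holds. Then every finitely generated group quasi-isometric to $\cO_K \rtimes \Lambda$ is commensurable with it.
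\end{cor}

For groups with simple spectrum, thin or not, Prop.~\ref{prop:twists} uses (AI) to list all the groups in a quasi-isometry class. Cor.~\ref{cor:geometries} counts the commensurability classes of lattices in the families of Filipkiewicz and Geng.

\begin{rmk}[\textbf{Sharpness}]
The arithmetic part has to be discarded in Thm.~\ref{thm:main}(i). The groups $\cO_K \rtimes \cO_K^\times$ for all fields $K$ of one signature are quasi-isometric, since Prop.~\ref{prop:model} assigns them the same Lie group. Note also that the theorem concerns eigenvalues only. It says nothing about nilpotent groups, and it is not a quasi-isometric classification of all polycyclic groups.
\end{rmk}

\begin{rmk}[\textbf{Earlier work}]
The model for Cor.~\ref{cor:fields} is Schwartz's theorem on nonuniform rank one lattices \cite{schwartz}. For solvable groups, Farb and Mosher \cite{farbmosher}, Eskin, Fisher and Whyte \cite{efw}, and Peng \cite{peng} showed in various abelian-by-abelian settings that quasi-isometries preserve the moduli of eigenvalues up to a \emph{real} linear change of parameters. Carrasco Piaggio and Sequeira \cite{cps} proved a similar statement for Heintze groups. Our geometric input is the recent bounded height theorem of \cite{openai}, quoted as Thm.~\ref{thm:height}.

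What is added here is that the change of parameters is \emph{rational} on the thin part. When $r = 1$, that step is just the six exponentials theorem or the four exponentials conjecture, a connection already known for $\Sol^4_{m,n}$ (see \cite{wall, hillman}). For larger $r$, transcendence alone does not suffice (Rmk.~\ref{rmk:skew}). Schanuel's conjecture was used to pass from geometric data to isogenies of tori by Prasad and Rapinchuk \cite{prasadrapinchuk}, in their work on length spectra of locally symmetric spaces.
\end{rmk}

Section~\ref{sec:background} sets up the eigenvalue data. Section~\ref{sec:measure} shows that a measure built from the Lyapunov exponents is a quasi-isometry invariant. Sections~\ref{sec:unconditional} and~\ref{sec:general} prove parts (ii) and (i) of Thm.~\ref{thm:main}, respectively. Section~\ref{sec:classes} gives the applications to commensurability.

\section{General background: eigenvalues of polycyclic groups}
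\label{sec:background}

\subsection{Characters and exponents}

By Mostow's construction of the algebraic hull (\cite{mostow}; see also \cite[Ch.~IV]{raghunathan}), every virtually polycyclic group has a finite-index subgroup of the following kind.

\begin{defn}[\textbf{Reduced groups}]
A polycyclic group $\Gamma$ is \emph{reduced} if it is a Zariski dense subgroup of $\mathbf{H}(\Z) \cap \mathbf{H}(\R)^0$, where $\mathbf{H} = \mathbf{U} \rtimes T \subseteq \op{GL}_m$ is a $\Q$-group, $\mathbf{U}$ is unipotent, $T$ is a torus acting faithfully on $\mathbf{U}$, and the image $\Lambda$ of $\Gamma$ in $T$ is torsion-free.
\end{defn}

We always replace a virtually polycyclic group by a reduced subgroup of finite index. Let $N = \Gamma \cap \mathbf{U}$, and let $\sN$ be the real points of its Zariski closure, with Lie algebra $\lie{n}$. Then $N$ is a cocompact lattice in $\sN$. Since $N$ contains $[\Gamma,\Gamma]$, the quotient $\mathbf{H}(\R)/\sN$ is abelian, so $T$ acts faithfully on $\lie{n}$. Thus $N$ is the set of elements of $\Gamma$ acting unipotently on $\lie{n}$, and is the maximal nilpotent normal subgroup.

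Let $\chi_1, \ldots, \chi_n$ be the weights of $T$, with multiplicity, on the quotients $\lie{n}^j/\lie{n}^{j+1}$ of the lower central series. Let $j_i \geq 1$ be the \emph{depth} $j$ at which $\chi_i$ occurs. The group $\Gal = \Gal(\overline{\Q}/\Q)$ permutes the weights of each depth. Their values on $\Lambda$ are algebraic units, because $\Gamma$ preserves a lattice in each quotient.

Write $\cU = \overline{\Z}^\times \otimes \Q$ additively, and let $c \in \Gal$ be complex conjugation. Put
\[ e = \tfrac{1}{2}(1 + c), \qquad \tau = \log|\cdot| \colon \cU \to \R . \]
Then $\tau \circ e = \tau$. Moreover $\tau$ is injective on $e\cU$, whose elements are represented by positive real numbers.

\begin{defn}[\textbf{Eigenvalue data}] ~
\begin{enumerate}[(i)]
    \item $Y = \Lambda \otimes \Q$, and $W = \Lambda \otimes \R$ is the \emph{height space}.
    \item $X \subseteq \Hom(Y, \cU)$ is the $\Q$-span of the $\chi_i$. It is a Galois submodule, and it separates the points of $Y$.
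    \item The \emph{exponents} are $\ell_i = \tau \circ \chi_i \in W^*$, and $L \subseteq W^*$ is their $\Q$-span. Composition with $\tau$ identifies $eX$ with $L$, sending $e\chi_i$ to $\ell_i$.
    \item The \emph{Lyapunov measure} is the finite measure $\nu = \sum_i j_i \, \delta_{\ell_i/j_i}$ on $W^*$.
\end{enumerate}
\end{defn}

These data do not change on passing to finite index. The corresponding objects for a second group $\Gamma'$ are written with primes.

By Zariski density, $X$ is the character group of $T$ tensored with $\Q$. So $T$ is $\Q$-simple when $X$ is irreducible. Two eigenvalue pairs are isogenous exactly when some isomorphism $Y \cong Y'$ identifies $X$ with $X'$ as spaces of $\cU$-valued functions. The module $X$ has no nonzero Galois-fixed vector, since $\cU$ has none. Hence Dirichlet's unit theorem for tori gives
\[ d = \dim eX = \dim_\Q L . \]

Let $E \subset \cU$ be a finite-dimensional Galois submodule, and let $\cG$ be a finite quotient of $\Gal$ through which the action on $E$ factors. We will use the \emph{Hecke algebra}
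\[ \cH = e\, \Q[\cG]\, e . \]
It acts on $eE$. If $E$ contains the values of $X$, it also acts on $L = eX$, and evaluation at any $y \in Y$ is an $\cH$-linear map $L \to eE$.

\begin{lemma}[\textbf{Consequences of discreteness}] \label{lemma:discrete} ~
\begin{enumerate}[(i)]
    \item The exponents span $W^*$. Thus $W$ embeds in $\Hom_\Q(L, \R)$.
    \item Every Galois submodule $Z \subseteq X$ is generated by $eZ$.
    \item For every finite-dimensional $\cH$-module $M$, composition with $\tau$ is an injective map
    \[ \Hom_{\cH}(M, eE) \otimes \R \to \Hom_\Q(M, \R) . \]
\end{enumerate}
\end{lemma}
\begin{proof}
The logarithmic embedding of the units of a number field has finite kernel and discrete image. Therefore
\begin{equation} \label{eq:dirichlet}
    u \in E \otimes \R \text{ and } \tau(\sigma u) = 0 \text{ for all } \sigma \in \cG
    \quad \Longrightarrow \quad u = 0 .
\end{equation}
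For (i) and (ii), take $E$ containing the values of $X$.

If all exponents vanish at $w \in W$, then \eqref{eq:dirichlet} applies to each $\chi_i(w)$. The $\chi_i$ embed $Y$ in $E^n$, so $w = 0$. This proves (i).

Let $Z'$ be a Galois complement in $Z$ to the submodule generated by $eZ$. Then $eZ' = 0$, so \eqref{eq:dirichlet} applies to every value of every element of $Z'$. This proves (ii).

For (iii), suppose $\tau \circ y = 0$. For $m \in M$ and $\sigma \in \cG$,
\[ \tau(\sigma y(m)) = \tau(e\sigma e\, y(m)) = \tau(y(e \sigma e\, m)) = 0 . \]
So $y(m) = 0$ by \eqref{eq:dirichlet}.
\end{proof}

By (ii), the eigenvalue pair is determined by the two $\Q$-subspaces $Y \subseteq W$ and $L \subseteq W^*$. Section~\ref{sec:measure} will recover $W$ and $L$ from the geometry. The problem is then to locate $Y$ inside $W$.

\begin{defn}[\textbf{Rational directions}] \label{defn:rational}
A \emph{rational direction} is a nonzero $w \in W$ at which all exponents take rational values. Write $W_0$ for the real span of the rational directions.
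\end{defn}

For a subspace $Y_1 \subseteq Y$, Lemma~\ref{lemma:discrete}(i) gives $Y_1 \otimes \R \subseteq \Hom_\Q(L|_{Y_1}, \R)$. Equality holds exactly when $Y_1 \otimes \R$ is spanned by rational directions. By the unit theorem, it also holds exactly when $\Lambda \cap Y_1$ is commensurable with the integer points of its Zariski closure. By the first description, there is a largest such subspace $Y_0$, and $Y_0 \otimes \R \subseteq W_0$. By the second, $Y_0$ corresponds to $T_0$. So the thin part of $\Gamma$ is described by
\[ Y/Y_0 \qquad \text{and} \qquad X_1 = \{ \chi \in X \mid \chi(Y_0) = 0 \} . \]

\subsection{The Lie group model}

A Lie group $G$ is \emph{real-triangulable} if $\op{ad} \lie{g}$ is upper triangular in some real basis. For $G$ connected and simply-connected, its \emph{height map} is the homomorphism onto the quotient of $\lie{g}$ by the common kernel of the diagonal characters. The following construction is standard. We include it in order to keep track of the exponents.

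\begin{prop}[\textbf{Real-triangulable model}] \label{prop:model}
A reduced group $\Gamma$ is quasi-isometric to a closed, connected, simply-connected, unimodular, real-triangulable subgroup $G \subseteq \op{GL}(m,\R)$ which is an extension
\[ 1 \to \sN \to G \xrightarrow{\ \pi\ } W \to 0 . \]
Here $\pi$ is the height map. For $Z \in \lie{g}$ lying over $a \in W$, the eigenvalues of $\op{ad} Z$ on $\lie{n}^j/\lie{n}^{j+1}$ are the $\ell_i(a)$ with $j_i = j$.
\end{prop}
\begin{proof}
Write $T(\R)^0 = A \times C$, with $A$ split and $C$ compact. Then $\mathbf{H}(\R)^0/\sN = V \times A \times C$, where $V = \mathbf{U}(\R)/\sN$ is a vector group. The projection of $\Lambda = \Gamma/N$ to the vector group $V \times A$ extends linearly to $W$, and the extension is injective by Lemma~\ref{lemma:discrete}(i). Let $G \subseteq \mathbf{U}(\R)A$ be the preimage of its image.

The group $C$ normalizes $G$, and $\Gamma$ is a discrete subgroup of $GC$. It is cocompact, since $N$ is cocompact in $\sN$ and $\Lambda$ is cocompact in $W \times C$. So $\Gamma$, $GC$ and $G$ are quasi-isometric.

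The group $\mathbf{U}(\R)A$ acts triangularly on $\lie{n}$ with diagonal characters $|\chi_i|$, and $G$ acts trivially on $\lie{g}/\lie{n}$. This gives the eigenvalues. By Lemma~\ref{lemma:discrete}(i), the common kernel of the diagonal characters is $\lie{n}$. Finally, $\sum_i \ell_i = 0$ because $\prod_i \chi_i$ takes values in $\Z^\times$, so $G$ is unimodular.
\end{proof}

\section{Invariance of the Lyapunov measure}
\label{sec:measure}

This section proves the following.

\begin{prop}[\textbf{The Lyapunov measure is a quasi-isometry invariant}] \label{prop:measure}
If $\Gamma$ and $\Gamma'$ are quasi-isometric, then there is a linear isomorphism $\Phi \colon W \to W'$ whose transpose carries $\nu'$ to $\nu$.
\end{prop}

\paragraph{Overview.}
A quasi-isometry preserves the cosets of $\sN$ with their intrinsic metrics. We take two large intrinsic balls, in cosets whose heights differ by $ta$, move one to the height of the other, and measure their intersection. As the radii vary, the exponential growth rate of this volume in $t$ determines the distribution of $\ell(a)$ under $\nu$. A related count, of endpoints of paths of length $O(t)$, is used in \cite{openai} to constrain the linear part of a quasi-isometry.

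\subsection{Quasi-isometries preserve height}

\begin{thm}[{\cite[Thm.~1.1 and the uniform bounded height theorem]{openai}}] \label{thm:height} ~
\begin{enumerate}[(i)]
    \item A finitely generated group quasi-isometric to a virtually polycyclic group is virtually polycyclic.
    \item Let $G$ be a connected, simply-connected, unimodular, real-triangulable Lie group with height map $\pi \colon G \to W$. For each quasi-isometry $F \colon G \to G$ there is $A \in \op{GL}(W)$ such that $\pi \circ F - A \circ \pi$ is bounded.
\end{enumerate}
\end{thm}

Let $G$ and $G'$ be the models of $\Gamma$ and $\Gamma'$, with left-invariant Riemannian metrics. Write $B(R) \subset \sN$ and $B'(R) \subset \sN'$ for balls about the identity in the \emph{intrinsic} metrics. Fix a quasi-isometry $F \colon G \to G'$ with $F(1) = 1$, and a coarse inverse $\overline{F}$.

\begin{lemma} \label{lemma:slabs}
There is a linear isomorphism $\Phi \colon W \to W'$ such that $\pi' F - \Phi \pi$ and $\pi \overline{F} - \Phi^{-1} \pi'$ are bounded. There are a constant $C$ and a compact set $\Omega \subset G'$ such that
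\[ F(x B(R)) \subseteq F(x)\, B'(CR)\, \Omega \qquad \text{for all } x \in G,\ R \geq 1 . \]
\end{lemma}
\begin{proof}
Apply Thm.~\ref{thm:height}(ii) to the quasi-isometry $(x,y) \mapsto (\overline{F}(y), F(x))$ of $G \times G'$, whose height space is $W \oplus W'$. Restricting to the two factors shows that $F$ and $\overline{F}$ each induce a linear map on heights, up to bounded error. These linear maps are mutually inverse because $F$ and $\overline{F}$ are coarse inverses.

Join $x$ to a point of $xB(R)$ by a chain $x = x_0, \ldots, x_k$ in $x\sN$, with $k \leq R+1$ and steps of length at most $1$. The points $y_i = F(x)^{-1}F(x_i)$ have uniformly bounded height. So $y_i = n_i \omega_i$, with $n_i \in \sN'$, $n_0 = 1$, and $\omega_i$ in a fixed compact set $\Omega$. Each
\[ n_i^{-1} n_{i+1} = \omega_i \, (y_i^{-1} y_{i+1}) \, \omega_{i+1}^{-1} \]
lies in a fixed compact subset of $\sN'$. Hence $n_k \in B'(CR)$.
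\end{proof}

\subsection{Intersections of balls}

Fix $a \in W$, choose $Z \in \lie{g}$ over $a$, and put $g_t = \exp(tZ)$. For $s_0, s_1 > 0$ and $\kappa \geq 1$, define
\[ D_t(\kappa) = B(\kappa e^{s_0 t}) \cap g_t\, B(\kappa e^{s_1 t})\, g_t^{-1} \subset \sN . \]
Define $g'_t$ and $D'_t(\kappa)$ in the same way from $\Phi a$.

\begin{lemma} \label{lemma:volume}
With respect to Haar measure on $\sN$,
\[ \lim_{t \to \infty} \frac{1}{t} \log \op{vol} D_t(\kappa)
    = \int_{W^*} \min\big(s_0,\ s_1 + \ell(a)\big) \, d\nu(\ell) . \]
\end{lemma}
\begin{proof}
Write $\op{ad} Z|_{\lie{n}} = S + M$, with $S$ and $M$ commuting derivations, $S$ semisimple and $M$ nilpotent. Choose an eigenbasis for $S$ adapted to the lower central series, in which the $i$th vector has depth $j_i$ and eigenvalue $\ell_i(a)$. In the resulting exponential coordinates, Haar measure is Lebesgue measure. By Guivarc'h's estimate \cite{guivarch}, for $R \geq 1$ the ball $B(R)$ lies between the boxes $|x_i| \leq (R/C)^{j_i}$ and $|x_i| \leq (CR)^{j_i}$.

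Conjugation by $g_t$ is $e^{tS}e^{tM}$. The automorphisms $e^{\pm tM}$ of $\sN$ have Lipschitz constants polynomial in $t$, so they change radii of balls by a factor $e^{o(t)}$. Hence $D_t(\kappa)$ lies between two boxes whose $i$th sides have length
\[ \exp\big( t \min(j_i s_0,\ j_i s_1 + \ell_i(a)) + o(t) \big) . \]
The sum of these minima is the stated integral.
\end{proof}

\begin{lemma} \label{lemma:compare}
There is $s_* > 0$, depending on $a$ and $F$, with the following property. For $s_0, s_1 \geq s_*$ there is $\kappa$ such that $\op{vol} D_t(1) \leq \kappa \op{vol} D'_t(\kappa)$ for all $t \geq 1$.
\end{lemma}
\begin{proof}
An element of $\sN'$ of length $O(t)$ in $G'$ is a unipotent matrix of norm $e^{O(t)}$. Its logarithm has norm $e^{O(t)}$, so it lies in $B'(e^{O(t)})$. The implied constants in each $O(t)$ below do not depend on $s_0$ or $s_1$. We choose $s_*$ so large that the elements of $\sN'$ in question lie in $B'(e^{s_* t})$.

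\paragraph{Step 1: $F$ sends $D_t(1)$ near $D'_t(C)$.}
Let $n \in D_t(1)$. By Lemma~\ref{lemma:slabs} at $x = 1$, the point $F(n)$ is at bounded distance from some $n' \in B'(Ce^{s_0 t})$. Since $n g_t \in g_t B(e^{s_1 t})$, the same lemma at $x = g_t$ gives
\[ F(n g_t) = F(g_t)\, m\, \omega, \qquad m \in B'(Ce^{s_1 t}), \quad \omega \in \Omega . \]
Put $u = (g'_t)^{-1} F(g_t)$ and $v = \omega F(n g_t)^{-1} n' g'_t$. Then
\[ (g'_t)^{-1} n' g'_t = u m v = (u m u^{-1})(uv) . \]
Both $u$ and $v$ have length $O(t)$, since $n$ and $ng_t$ are at distance $O(t)$. The displayed equation shows that $uv \in \sN'$, so $uv \in B'(e^{s_* t})$.

The height of $u$ is bounded, so $u = n_1 \omega_1$ with $\omega_1$ bounded and $n_1 \in B'(e^{s_* t})$. Conjugation by $\omega_1$ is uniformly Lipschitz on $\sN'$. After enlarging $C$, we get $umv \in B'(Ce^{s_1 t})$. Thus $n' \in D'_t(C)$.

\paragraph{Step 2: Count separated points.}
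Choose a maximal subset of $D_t(1)$ whose points are $R_0$-separated in $G$, where $R_0$ is a large constant. Its cardinality is at least a constant multiple of $\op{vol} D_t(1)$. For $R_0$ large enough, the corresponding balls $n' B'(1)$ are disjoint. They lie in $D'_t(C+1)$, because $(g'_t)^{-1} B'(1) g'_t \subseteq B'(e^{s_* t})$. Comparing volumes proves the lemma.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:measure}]
Identify $W'$ with $W$ by $\Phi$. Apply Lemmas~\ref{lemma:volume} and~\ref{lemma:compare} to both $F$ and $\overline{F}$. For each $a$ and all large $s_0$ and $s_1$, the quantity
\[ s_1 \nu(W^*) + \int \min\big(s_0 - s_1,\ \ell(a)\big) \, d\nu(\ell) \]
is then unchanged when $\nu$ is replaced by $\nu'$. Varying $s_1$ with $s_0 - s_1$ fixed shows that $\nu$ and $\nu'$ have the same mass. They therefore give the same function $s \mapsto \int \min(s, \ell(a))\, d\nu$ on $\R$.

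The second derivative of this function is minus the image of $\nu$ under $\ell \mapsto \ell(a)$. Choosing $a$ to separate the finitely many atoms of $\nu + \nu'$ gives $\nu = \nu'$.
\end{proof}

\begin{cor} \label{cor:identify}
For quasi-isometric $\Gamma$ and $\Gamma'$ we may identify $W' = W$ so that $\nu' = \nu$, $L' = L$ and $W'_0 = W_0$. In particular, $r' = r$ and $d' = d$.
\end{cor}
\begin{proof}
The space $L$ is the $\Q$-span of the support of $\nu$, and it determines $W_0$.
\end{proof}

We use this identification from now on. Thus $Y$ and $Y'$ are two rational structures on $W$, and $L$ carries two Hecke actions, one as $eX$ and one as $eX'$.

\section{Rigidity from known transcendence results}
\label{sec:unconditional}

This section proves parts (b)--(d) of Thm.~\ref{thm:main}(ii). The only transcendence result needed is the following.

\begin{thm}[Waldschmidt--Masser \cite{waldschmidt}; see \cite{dasgupta} for an exposition] \label{thm:wm}
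Let $P \times Q \to \C$ be a bilinear pairing of nonzero $\Q$-vector spaces of dimensions $p$ and $q$, whose values are logarithms of algebraic numbers. Suppose its matrix has rank less than $pq/(p+q)$. Then the pairing vanishes on $P_1 \times Q_1$ for some subspaces with
\[ \frac{\dim P_1}{p} + \frac{\dim Q_1}{q} > 1 . \]
\end{thm}

Note that $P_1$ and $Q_1$ are then both nonzero. We apply the theorem to the space of \emph{logarithmic vectors}
\[ \cY = \{ w \in W \mid \ell(w) \in \tau(\cU) \text{ for all } \ell \in L \} . \]
This space depends only on $W$ and $L$, and it contains both $Y$ and $Y'$. We regard its elements as $\Q$-linear maps $L \to e\cU$.

\begin{prop}[\textbf{Finiteness}] \label{prop:finite}
If $W_0 = 0$, then only finitely many pairs $(Y', X')$ arise from groups $\Gamma'$ quasi-isometric to $\Gamma$.
\end{prop}
\begin{proof}
~
\paragraph{Step 1: $\cY$ is finite-dimensional.}
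This is a theorem of Emsalem \cite{emsalem}, and we recall how it follows from Thm.~\ref{thm:wm}. We claim that a real subspace of $\R^p$ with no nonzero rational vector contains at most $p(p-1)$ vectors that are $\Q$-independent and have logarithms of algebraic numbers as coordinates. This is clear for $p \leq 1$.

Suppose there are $q > p(p-1)$ such vectors. Their matrix has rank at most $p - 1 < pq/(p+q)$. By Thm.~\ref{thm:wm}, some rational subspace of dimension $p' < p$ contains more than $qp'/p \geq p'(p'-1)$ independent rational combinations of them. This contradicts the claim for $p'$, so the claim follows by induction.

\paragraph{Step 2: There are finitely many Hecke actions.}
Let $E$ be the Galois module generated by the values of the maps in $\cY$. It is finite-dimensional by Step 1, and it does not depend on $\Gamma'$. By Lemma~\ref{lemma:discrete}(ii) it contains the values of $X'$. So each $\Gamma'$ gives an action on $L$ of one fixed algebra $\cH$. Since
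\[ e\sigma e \cdot e\chi'_i = \tfrac12 \big( e\sigma\chi'_i + e\sigma c\chi'_i \big) \]
and $\Gal$ preserves depths, each $e \sigma e$ sends each atom of $\nu$ to the average of two atoms. The atoms span $L$, so only finitely many actions are possible.

\paragraph{Step 3: The action determines $Y'$.}
The elements of $\cY$ that are equivariant for a given action form a $\Q$-space of dimension at most $r$, by Lemma~\ref{lemma:discrete}(iii). This space contains $Y'$, so it equals $Y'$. Finally, $Y'$ and $L$ determine $X'$.
\end{proof}

The next two proofs use the following observation. If $X$ is irreducible or $r = 1$, then
\begin{equation} \label{eq:nozero}
    \ell(y) \neq 0 \qquad \text{for all nonzero } \ell \in L \text{ and nonzero } y \in Y .
\end{equation}
This is clear for $r = 1$. If $X$ is irreducible, then evaluation at $y$ is a nonzero Galois map $X \to \cU$, hence injective. It sends $eX$ into $e\cU$, where $\tau$ is injective.

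\begin{prop}[\textbf{Recovering the torus}] \label{prop:half}
If $X$ is irreducible and $2r < d$, then $X' \cong X$ as Galois modules.
\end{prop}
\begin{proof}
Pair $L$ with $Y \oplus Y'$ by $(\ell, (y,y')) \mapsto \ell(y) - \ell(y')$. Consider subspaces $P \subseteq L$ and $Z \subseteq Y \oplus Y'$ that annihilate each other and satisfy
\begin{equation} \label{eq:slope}
    \dim P > 2r - \dim Z .
\end{equation}
One example is $(L, 0)$. Among the examples with $Z \subseteq 0 \oplus Y'$, choose one with $Z$ maximal. Put $p = \dim P$ and $q = 2r - \dim Z$.

The real span of $Z \subseteq Y'$ in $W$ has dimension $\dim Z$. So the pairing of $P$ with $(Y \oplus Y')/Z$ has rank at most
\[ r - \dim Z \leq q/2 < pq/(p+q) . \]
Thm.~\ref{thm:wm} gives $0 \neq P_1 \subseteq P$ and $Z_1 \supsetneq Z$ annihilating each other, with
\[ \dim P_1 > \frac{p}{q}\,(2r - \dim Z_1) . \]
This pair also satisfies \eqref{eq:slope}. By maximality, $Z_1$ contains some $(y, y')$ with $y \neq 0$.

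For $0 \neq \ell \in P_1$ we have $\ell(y) = \ell(y')$, and this number is nonzero by \eqref{eq:nozero}. So the Galois submodules $X(y)$ and $X'(y')$ of $\cU$ intersect nontrivially. The first is isomorphic to the irreducible module $X$, and the second is a quotient of $X'$. Hence $X' \cong X \oplus X''$ for some $X''$. Since $\dim eX' = d = \dim eX$, we have $eX'' = 0$. Lemma~\ref{lemma:discrete}(ii) gives $X'' = 0$.
\end{proof}

\begin{prop}[\textbf{Recovering the subgroup}] \label{prop:small}
If $X$ is irreducible or $r = 1$, and if $r(r+1) < d$, then $\cY = Y$. Consequently $Y' = Y$ and $X' = X$.
\end{prop}
\begin{proof}
Suppose $w \in \cY \smallsetminus Y$. The pairing of $L$ with $Y + \Q w$ has rank $r$, which is less than $d(r+1)/(d+r+1)$. Let $P_1 \subseteq L$ and $Q_1 \subseteq Y + \Q w$ be as in Thm.~\ref{thm:wm}. By \eqref{eq:nozero}, $Q_1 \cap Y = 0$. So $\dim Q_1 = 1$, and
\[ p := \dim P_1 > dr/(r+1) > r^2 . \]

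Now $P_1$ annihilates a nonzero vector of $W$, so its pairing with $Y$ has rank at most $r - 1$. This is less than $pr/(p+r)$. A second application of Thm.~\ref{thm:wm} contradicts \eqref{eq:nozero}.
\end{proof}

\section{The general case}
\label{sec:general}

This section proves Thm.~\ref{thm:main}(i), in the following form.

\begin{prop}[\textbf{Rigidity of the thin part}] \label{prop:general}
Assume (AI), and let $L_1 \subseteq L$ be the annihilator of $W_0$.
\begin{enumerate}[(i)]
    \item $W_0 = Y_0 \otimes \R = Y'_0 \otimes \R$. In particular, $\Gamma$ is thin if and only if it has no rational direction.
    \item The two Hecke actions on $L$ preserve $L_1$ and agree on it.
    \item $Y/Y_0 = Y'/Y'_0$ inside $W/W_0$, and $X_1 = X'_1$ as spaces of functions on this subspace.
\end{enumerate}
\end{prop}

\begin{rmk} \label{rmk:skew}
The argument of Prop.~\ref{prop:small} cannot be extended to prove this, because a subspace can contain more logarithmic vectors than its dimension even under (AI). If $x,y,z$ are $\Q$-independent logarithms, then $(y,-x,0)$, $(z,0,-x)$ and $(0,z,-y)$ are $\Q$-independent and lie in a plane. So we have to identify the Hecke action. The extra information is that $\nu$ defines an inner product for which \emph{both} actions are $*$-representations.
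\end{rmk}

\subsection{A lemma on two representations}

\begin{lemma} \label{lemma:tworeps}
Let $\mathcal{B}$ be a finite-dimensional $C^*$-algebra and $Q$ a finite-dimensional $\mathcal{B}$-module. Let $\rho$ and $\rho'$ be unital $*$-representations of $\mathcal{B}$ on one finite-dimensional Hilbert space $V$. Let $S$ and $S'$ be linear spaces of maps $Q \to V$, equivariant for $\rho$ and $\rho'$ respectively. Suppose there is a nonempty open $\mathcal{B}^\times$-invariant set $O \subseteq Q$ such that
\[ A(q) := Sq = S'q \quad \text{for } q \in O, \qquad
    \sum_{q \in O} A(q) = V, \qquad \bigcap_{q \in O} A(q) = 0 . \]
Then $\rho = \rho'$.
\end{lemma}
\begin{proof}
Self-adjoint idempotents span $\mathcal{B}$. Let $\epsilon$ be one, and consider the orthogonal projections $p = \rho(\epsilon)$ and $p' = \rho'(\epsilon)$. Put $b = (1-p')p$. It suffices to show $b = 0$. This says that the image of $p$ lies in that of $p'$, and then $p = p'$ by symmetry.

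\paragraph{Step 1: $b$ and $b^*$ preserve every $A(q)$.}
For $z \in \C^\times$ let $g_z = 1 - \epsilon + z\epsilon$. For $q \in O$,
\[ \rho(g_z) A(q) = A(g_z q) = \rho'(g_z) A(q) . \]
So $A(q)$ is preserved by the two mutually inverse operators
\[ (1 - p' + z^{-1}p')(1 - p + zp) \qquad \text{and} \qquad (1 - p + z^{-1}p)(1 - p' + zp') . \]
As this holds for all $z$, it is preserved by their coefficients. The coefficient of $z$ in the first is $b$. The coefficient of $z^{-1}$ in the second is $p(1-p') = b^*$.

\paragraph{Step 2: $bV \subseteq (1-p')A(q)$ for every $q \in O$.}
Put $q_2 = (1-\epsilon)q$. For $x$ in a neighborhood of $\epsilon q$ in $\epsilon Q$, we have $x + q_2 \in O$. Using first $S$ and then $S'$,
\[ pA(x + q_2) = Sx, \qquad (1-p')A(x + q_2) = S'q_2 = (1-p')A(q) . \]
Since $b = bp = (1-p')b$, Step 1 gives
\[ bSx = bA(x + q_2) \subseteq (1-p')A(x + q_2) = (1-p')A(q) . \]
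The right side does not depend on $x$. The vectors $x$ span $\epsilon Q$, so the spaces $Sx$ span $pV$. This proves the claim.

\paragraph{Step 3: $b = 0$.}
By Steps 2 and 1,
\[ b^*bV \subseteq b^*(1-p')A(q) = b^*A(q) \subseteq A(q) \]
for every $q \in O$. Hence $b^*b = 0$.
\end{proof}

\subsection{Proof of rigidity of the thin part}

\begin{proof}[Proof of Prop.~\ref{prop:general}]
Choose $E$ containing the values of $X$ and $X'$, and put
\[ \mathcal{B} = e\,\C[\cG]\,e, \qquad Q = \Hom_\Q(eE, \C), \qquad V = \Hom_\Q(L, \C) . \]
The algebra $\mathcal{B}$ is a corner of the group $C^*$-algebra of $\cG$. It acts on $Q$, which is the $c$-fixed part of the contragredient of $E \otimes \C$. In the same way, the identifications $L = eX$ and $L = eX'$ give two actions $\rho$ and $\rho'$ on $V$.

\paragraph{Step 1: $\rho$ and $\rho'$ are $*$-representations for one inner product.}
The positive definite form $\sum_i j_i^{-1} |\xi(\chi_i)|^2$ on $\Hom_\Q(X,\C)$ is $\cG$-invariant, since $\cG$ permutes the weights of each depth. So $\rho$ is a $*$-representation for its restriction to the $c$-fixed part $V$. There $\xi(\chi_i) = \xi(e\chi_i)$, and the form equals
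\[ \sum_i j_i^{-1} |\xi(\ell_i)|^2 = \int |\xi(\ell)|^2 \, d\nu(\ell) . \]
Since $\nu' = \nu$, the same form works for $\rho'$.

\paragraph{Step 2: Replace the logarithms by variables.}
Each $y \in Y$ is an $\cH$-linear map $L \to eE$, and so gives a $\rho$-equivariant map $Q \to V$, $q \mapsto q \circ y$. Let $S$ be the complex span of these maps, and define $S'$ from $Y'$. The images of the maps in $S$ span $V$, because no nonzero element of $L$ vanishes on all of $Y$. At the point $\tau \in Q$,
\[ S\tau = W \otimes \C = S'\tau . \]

The coordinates of $\tau$ in a rational basis of $Q$ are $\Q$-independent logarithms of algebraic numbers. By (AI), a polynomial on $Q$ with rational coefficients that vanishes at $\tau$ is identically zero. This is the only use of (AI). Applying it to minors of size $r+1$ shows that $\dim(Sq + S'q) \leq r$ for all $q \in Q$.

Let $O$ be the set where $Sq$ and $S'q$ both have dimension $r$. It is Zariski open, it is $\mathcal{B}^\times$-invariant, and it contains $\tau$. On $O$ we have $Sq = S'q =: A(q)$.

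\paragraph{Step 3: $A_0 := \bigcap_{q \in O} A(q)$ equals $W_0 \otimes \C$.}
For fixed $v \in V$, the condition $v \in A(q)$ is given on $O$ by the vanishing of minors. Rational points are Zariski dense in $O$, so $A_0$ is already the intersection over the rational points. Hence $A_0$ is defined over $\Q$. It lies in $A(\tau) = W \otimes \C$, so it lies in $W_0 \otimes \C$.

Conversely, if $v$ is a rational direction, then those minors have rational coefficients and vanish at $\tau$. They vanish identically, so $v \in A_0$.

\paragraph{Step 4: Proof of (ii).}
For either action, $\mathcal{B}^\times$ permutes the spaces $A(q)$, and so preserves $A_0$. Invertible elements span $\mathcal{B}$, so $A_0$ is a submodule for both actions. By Step 3, so is its annihilator $L_1$.

Identify $V/A_0$ with the orthogonal complement of $A_0$. By Step 1 it carries two $*$-representations. The spaces $A(q)/A_0$ span it and have zero intersection. By Lemma~\ref{lemma:tworeps}, the two actions agree on $V/A_0 = \Hom_\Q(L_1, \C)$, and hence on $L_1$.

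\paragraph{Step 5: Proof of (i) and (iii).}
By Step 4, restriction to $L_1$ maps both $Y$ and $Y'$ into the same space
\[ M = \Hom_{\cH}(L_1, eE) . \]
By Lemma~\ref{lemma:discrete}(iii), $M \otimes \R$ embeds in $\Hom_\Q(L_1, \R)$. The restriction map $W \to \Hom_\Q(L_1,\R)$, whose kernel is $W_0$, is therefore the real extension of the rational map $Y \to M$. So $W_0 = (Y \cap W_0) \otimes \R$, which gives $Y \cap W_0 = Y_0$. The same holds for $Y'$. This proves (i).

The images of $Y$ and $Y'$ are rational subspaces of $M$ with the same real span $W/W_0$. So they are equal. Finally, $eX_1$ and $eX'_1$ both consist of the $e\cU$-valued linear functions on this subspace whose logarithms lie in $L_1$. By Lemma~\ref{lemma:discrete}(ii), $X_1 = X'_1$.
\end{proof}

\section{Commensurability classes}
\label{sec:classes}

By Thm.~\ref{thm:height}(i), a finitely generated group quasi-isometric to $\Gamma$ has a reduced subgroup $\Gamma'$ of finite index. It remains to rebuild $\Gamma'$ from its weights.

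\begin{lemma} \label{lemma:rebuild}
Suppose $N$ and $N'$ are abelian, and some isomorphism $Y \cong Y'$ matches the lists $(\chi_i)$ and $(\chi'_i)$. Suppose the $\chi_i$ are distinct in $\Hom(Y,\cU)$, and that either all of them are nonzero or $r = 1$. Then $\Gamma$ and $\Gamma'$ are commensurable.
\end{lemma}
\begin{proof}
After passing to finite index, $\Lambda = \Lambda'$, and $\chi_i = \chi'_i$ as homomorphisms to $\overline{\Q}^\times$. Since the characters are distinct, the $\Lambda$-modules $N \otimes \Q$ and $N' \otimes \Q$ are diagonalizable and isomorphic over $\overline{\Q}$. They are then isomorphic over $\Q$. So $N \rtimes \Lambda$ and $N' \rtimes \Lambda$ are commensurable.

Either $\Lambda \cong \Z$, or some element of the abelian group $\Lambda$ acts on $N$ without eigenvalue $1$. In both cases $H^2(\Lambda, N \otimes \Q) = 0$. So the extension class of $\Gamma$ in $H^2(\Lambda,N)$ has some finite order $k$. Pushing out along multiplication by $k$ on $N$ embeds $\Gamma$ with finite index in $N \rtimes \Lambda$. The same applies to $\Gamma'$.
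\end{proof}

\subsection{Groups of units in a number field}

\begin{proof}[Proof of Cor.~\ref{cor:fields}]
For $\Gamma = \cO_K \rtimes \Lambda$, the weights $\chi_i$ are the $n$ embeddings of $K$, each of depth $1$. The module $X$ is a nonzero quotient of the permutation module $\Q^n$ and has no fixed vectors. So it is the irreducible standard representation of $S_n$, and $\dim eX$ is the unit rank $d$.

If $r < d$, then $\Gamma$ is thin. Indeed, by \eqref{eq:nozero}, a nonzero $Y_0$ would have $\dim Y_0 = \dim L|_{Y_0} = d$. So Prop.~\ref{prop:small} or Prop.~\ref{prop:general}, according to the hypothesis, gives $Y' = Y$ and $X' = X$.

Let $k$ be the number of distinct weights of $\Gamma'$. The permutation module on them maps onto $X$, and it also contains a trivial summand. Hence $k \geq n$. On the other hand,
\[ k \leq \sum_i j'_i = \nu'(W^*) = \nu(W^*) = n . \]
So $\Gamma'$ has exactly $n$ weights, all distinct and of depth $1$, and $N'$ is abelian. The permutation module on these weights is $\Q \oplus X$.

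It follows that $S_n$ permutes the $\chi'_i$ faithfully, and that each transposition fixes $n-2$ of them. An automorphism of $S_n$ preserving transpositions is inner, so after renumbering this is the standard action. The stabilizer $S_{n-1}$ fixes only a line in $X$. Hence $\chi'_i = t\chi_i$ for all $i$ and a single $t \in \Q^\times$. Now apply Lemma~\ref{lemma:rebuild}, with multiplication by $t^{-1}$ as the isomorphism $Y \to Y'$.
\end{proof}

\subsection{Groups with simple spectrum}

Say that $\Gamma$ has \emph{simple spectrum} if $N$ is abelian, the exponents $\ell_i$ are distinct, and either all exponents are nonzero or $r = 1$. Since $\chi_i$ and $c\chi_i$ have the same exponent, $c$ then acts trivially on $X$. So $L = X$, and we get an action $\theta \colon \Gal \to \op{GL}(L)$ permuting the $\ell_i$.

\begin{prop}[\textbf{The groups in a quasi-isometry class}] \label{prop:twists}
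Assume (AI), and let $\Gamma$ have simple spectrum. Consider the continuous actions $\theta' \colon \Gal \to \op{GL}(L)$ such that
\begin{enumerate}[(i)]
    \item $\theta'$ permutes the $\ell_i$, and $\theta'(c) = 1$;
    \item $\theta'$ has no nonzero fixed vector; and
    \item $\theta'$ agrees with $\theta$ on $L_1$.
\end{enumerate}
Each determines a commensurability class of groups quasi-isometric to $\Gamma$, and every finitely generated group quasi-isometric to $\Gamma$ lies in one of these classes. In particular, if $\Gamma$ is thin then there is only one class.
\end{prop}
\begin{proof}
~
\paragraph{Step 1: From groups to actions.}
Let $\Gamma'$ be quasi-isometric to $\Gamma$. All atoms of $\nu' = \nu$ have mass $1$. So all depths $j'_i$ equal $1$, and $\Gamma'$ has simple spectrum with the same exponents. Its action $\theta'$ satisfies (i) and (ii), and it satisfies (iii) by Prop.~\ref{prop:general}(ii).

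By Lemma~\ref{lemma:discrete}(iii), $Y'$ is the set of all $\theta'$-equivariant elements of $\cY$. So $\theta'$ determines $Y'$ and the weights $\chi'_i$. By Lemma~\ref{lemma:rebuild}, it determines $\Gamma'$ up to commensurability.

\paragraph{Step 2: From actions to groups.}
Given $\theta'$, let $F$ be the totally real Galois field cut out by its kernel, and put
\[ Y' = \{ y \in \Hom_{\theta'}(L, \cO_F^\times \otimes \Q) \ \mid\ y|_{L_1} \in Y|_{L_1} \} . \]
By the Dirichlet--Herbrand unit theorem, $(\cO_F^\times \otimes \Q) \oplus \Q$ is the regular representation of $\Gal(F/\Q)$. By (ii), the equivariant maps $L/L_1 \to \cO_F^\times \otimes \Q$ therefore form a space of dimension $\dim L/L_1 = \dim Y_0$. By (iii) and complete reducibility, every element of $Y|_{L_1} = Y/Y_0$ extends to an element of $Y'$. So $\dim Y' = r$.

The space $W$ contains the whole annihilator of $L_1$ in $\Hom_\Q(L,\R)$, so it contains the logarithms of the elements of $Y'$. By Lemma~\ref{lemma:discrete}(iii), $Y' \otimes \R = W$.

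Choose a lattice $\Lambda' \subset Y'$ on which all $y(\ell_i)$ are totally positive units of $F$. Let $R \subset \cO_F^n$ be the ring of tuples with $\sigma x_i = x_{\sigma(i)}$, where $\sigma$ permutes the indices through $\theta'$. It is the ring of integers of a totally real \'etale algebra of degree $n$, hence a lattice in $\R^n$. It contains each $(y(\ell_i))_i$, for $y \in \Lambda'$, as a unit. So $R \rtimes \Lambda'$ is a cocompact lattice in $\R^n \rtimes W$, where $W$ acts diagonally with exponents $\ell_i$. This Lie group does not depend on $\theta'$, and $\theta' = \theta$ gives the class of $\Gamma$.
\end{proof}

\subsection{The geometries \texorpdfstring{$\R^n \rtimes \R$}{Rn by R}}

Let $n \geq 2$, and let $v \in \R^n$ have distinct entries with sum $0$. Let $G_v = \R^n \rtimes \R$, where $t$ acts by $\op{diag}(e^{tv_i})$. For $n = 3$ these groups include the $\Sol^4_{m,n}$, and for $n = 4$ they include the infinite family in \cite{geng}. A lattice in $G_v$ meets the nilradical in a lattice \cite[Ch.~III]{raghunathan}. It is therefore of the form $\Z^n \rtimes \Z$ with eigenvalues $e^{tv_i}$ for some $t \neq 0$. It has simple spectrum, with $r = 1$ and
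\[ d = \dim_\Q (\Q v_1 + \cdots + \Q v_n) . \]

\begin{cor}[\textbf{Lattices in the diagonal geometries}] \label{cor:geometries}
Suppose $G_v$ has a lattice.
\begin{enumerate}[(i)]
    \item If $d = 1$, then the entries of $v$ are symmetric about $0$, and $G_v$ has exactly one commensurability class of lattices for each real quadratic field.
    \item Suppose $d \geq 3$, or $d = 2$ and (AI) holds. Then all finitely generated groups quasi-isometric to $G_v$ are commensurable. If two integer polynomials with distinct positive roots both define $G_v$, then the roots of one are a fixed rational power of the roots of the other.
\end{enumerate}
\end{cor}
\begin{proof}
In (i), the module $X$ of a lattice is $1$-dimensional and nontrivial, and $c$ acts trivially on it. So it is the sign character of a real quadratic field, and $-1$ permutes the exponents. The units of that field have rank $1$, so by Lemma~\ref{lemma:rebuild} the field determines the class. Different fields give different classes, since $X$ is a commensurability invariant. To realize a given field, scale $v$ to have integer entries and take $e^t$ to be a totally positive unit of that field other than $1$.

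In (ii), $W_0 = 0$. Prop.~\ref{prop:small} or Prop.~\ref{prop:general} gives $Y' = Y$ for any $\Gamma'$ quasi-isometric to a lattice $\Gamma$ of $G_v$. Since $\nu' = \nu$, the group $\Gamma'$ has simple spectrum with the same exponents. So Lemma~\ref{lemma:rebuild} applies. The equality $Y' = Y$ says that a generator of $\Lambda'$ is a rational multiple of a generator of $\Lambda$, which is the claim about roots.
\end{proof}

In dimension $5$, case (i) consists of the geometries with $v = (a, -a, b, -b)$ and $a/b$ rational. Given (AI), every other member of Geng's family has a single commensurability class of lattices. For the members whose four eigenvalues satisfy no rational relation other than summing to zero, this holds without (AI).

\end{document}
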